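\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newcommand{\CC}{{\cal C}}
\newcommand{\NN}{{\cal N}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\SkCat}{\mathrm{SkCat}}
\newcommand{\SkAlg}{\mathrm{SkAlg}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\begin{document}
\title{Skein modules of 3-manifolds.\\
Stable ideals and finiteness away from roots of 1}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. Let $M$ be a compact oriented 3-manifold, $G$ a connected
reductive group, and $q$ a quantum parameter in an arbitrary field which is
not a root of unity. For closed $M$ it is proved that the $G$-skein module is
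finite-dimensional, with an explicit bound independent of $q$. For $M$ with
boundary it is proved that the skein module is holonomic and has finite length
over the skein algebra of the boundary. Thus Witten's finiteness conjecture and
its version with boundary hold for all $G$ and all such $q$.

\section{Introduction.}

The skein module of an oriented 3-manifold is spanned by ribbon graphs colored
by representations of a quantum group, subject to the relations that hold in a
ball. The group $SL_2$ gives the Kauffman bracket skein module. Witten
conjectured that the skein module of a closed manifold is finite-dimensional.
Gunningham, Jordan and Safronov proved this over ${\mathbb C}(q)$ by means of
deformation quantization modules [GJS]. Their result covers transcendental $q$,
but not a prescribed algebraic value such as $q=2$.

For a manifold with boundary the expected statement is that the skein module is
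finitely generated and holonomic over the boundary; see [GJS] and [D]. For
generic $q$, versions of this were proved by Belletti and Detcherry for the
Kauffman bracket [BD], and by Jordan and Romaidis for $SL_2$ and $GL_2$ [JR].
To our knowledge the case of a general group $G$ has remained open, as has the
case of an arbitrary $q$ that is not a root of unity.

We treat all connected reductive groups, over any field, and assume only that
$q$ is not a root of unity (Conditions 2.1 and 2.2). The skein module of a
closed manifold is finite-dimensional, and a bound for its dimension is read
from a Heegaard diagram (Theorem 5.1). The skein module of a manifold with
boundary is holonomic, in the sense that its internal version has half the
growth exponent of the boundary algebra, and it has finite length
(Theorem 5.2). For the Kauffman bracket at a root of unity of order $l$, a
uniform bound survives for links whose complexity is at most a fixed multiple
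of $l$ (Theorem 5.3). We do not compute the dimensions, and we do not claim that
they are independent of $q$.

The argument has a parallel in Panov's paper on quantum solvable algebras [P]. He considers
ideals stable under the quantum adjoint action. On twisted Laurent polynomials
this action is diagonal and separates monomials, so a stable ideal is generated
by central elements [P, Lemma 3.17]. This leads to the formula $l^{d/2}$ for the
dimension of an irreducible representation on a leaf of dimension $d$. His
operators are derivatives, at a root of unity, of conjugations by monomials. We
use the conjugations themselves, whose skein counterpart is encircling by a
loop, and a cutoff $n$ takes the place of $l$. The action is again diagonal,
stable ideals are trivial (Theorem 2.10), and the modules have size of order
$n^{d/2}$ (Theorem 3.4 and Proposition 4.1).

Two ideas are borrowed. The projector of Lemma 2.6 is a truncated form
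of Lickorish's element $\omega$ with its killing property [L]. Deducing finite
length from growth estimates is Bernstein's method [B], and the count in
Proposition 4.1 follows Joseph's proof of Bernstein's inequality
[Co, Chapter 9].

\section{On the adjoint action and stable ideals}

In this section we introduce the adjoint action on skeins. Its main consequence
is Theorem 2.10.

Let $G$ be a connected reductive complex group with character lattice $\Lambda$,
dominant weights $\Lambda^+$ and Weyl group $W$. Let $\rho$ be the half-sum of
the positive roots. Fix a positive definite $W$-invariant form with
$(\Lambda,\Lambda)\subset\frac1d{\mathbb Z}$, and write $|\lambda|$ for the
norm. Let $k$ be a field and $q=v^d$, where $v\in k^*$ is not a root of unity.
We evaluate elements of $k[\Lambda]$ by the rule
$e^\nu(q^{2\xi})=q^{2(\nu,\xi)}$.

\st{Condition 2.1}. $\CC$ is a semisimple $k$-linear ribbon category. Its simple
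objects $V_\lambda$, $\lambda\in\Lambda^+$, have endomorphism ring $k$. They
have the same duals and tensor product multiplicities as the irreducible
representations of $G$.

\st{Condition 2.2}. A loop colored by $V_\mu$ around a strand colored by
$V_\lambda$ acts by the scalar
$\epsilon_\mu\,\ch V_\mu(q^{2(\lambda+\rho)})$, where $\epsilon_\mu=\pm1$.

\medskip
These conditions hold for the finite-dimensional type 1 modules over
$U_q({\mathfrak g})$ with weights in $\Lambda$, and all $\epsilon_\mu=1$; see
[Ja, 5.17, 6.26] and [BK, \S3.3]. They also hold for the idempotent completion
of the Temperley--Lieb category, with $G=SL_2$, $q=A^2$ and
$\epsilon_n=(-1)^n$ [T, Chapter XII]. The latter defines the Kauffman bracket
skein module.

For an object $X$ we write $\dim X$ for the dimension of the corresponding
representation of $G$. The {\it size} $|X|$ is the largest $|\lambda|$ such that
$V_\lambda$ occurs in $X$. Then $|X^*|=|X|$ and $|X\otimes Y|\le|X|+|Y|$. By
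Weyl's dimension formula there is $c>0$ with
$$
D(n):=\sum_{|\lambda|\le n}(\dim V_\lambda)^2\ \sim\ c\,n^{\dim G}
\qquad(n\to\infty).\eqno(2.1)
$$

\st{Definition 2.3} ([GJS], [C]). Let $N$ be a compact oriented 3-manifold and
$X$ a finite set of colored framed points of $\partial N$. The space $\Sk(N;X)$
is spanned by the $\CC$-colored ribbon graphs in $N$ with boundary $X$, modulo
the linear relations given in balls by the Reshetikhin--Turaev functor. We put
$\Sk(N)=\Sk(N;\emptyset)$.

For a closed oriented surface $\Sigma$, the category $\SkCat(\Sigma)$ has the
sets $X$ as objects and the skeins in $\Sigma\times I$ as morphisms. The
endomorphism algebra of $\emptyset$ is $\SkAlg(\Sigma)$. A {\it module} over
$\SkCat(\Sigma)$ is a linear functor to vector spaces. Gluing a collar makes
$\Sk(N;-)$ a module over $\SkCat(\partial N)$.

\st{Definition 2.4}. Suppose that a disc $\Delta\subset N$ meets a ribbon graph
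transversally in strands, and that $\partial\Delta$ misses the graph. The
{\it adjoint action} $\Ad_\Delta(V)$ adds the loop $\partial\Delta$, colored by
$V$ and framed by $\Delta$. We extend it to linear combinations of colors.

\medskip
If $G$ is a torus, then $\SkAlg(\Sigma)$ is an algebra of twisted Laurent
polynomials. For a vertical disc in $\Sigma\times I$ the adjoint action is
conjugation by a monomial. In general, Condition 2.2 and the naturality of the
braiding give the following.

\st{Property 2.5}. Let $Y$ be the tensor product of the colors passing through
$\Delta$. Then $\Ad_\Delta(V_\mu)$ amounts to inserting the endomorphism of $Y$
that acts on the $V_\lambda$-isotypic part by the scalar of Condition 2.2.

\st{Lemma 2.6}. There is a constant $\kappa$, depending only on $G$ and the
form, with the following property. For each integer $n\ge1$ there is a linear
combination $\omega_n$ of colors of size at most $\kappa n$ whose loop acts by
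$1$ on $V_0$ and by $0$ on every $V_\lambda$ with $0<|\lambda|\le n$.

\st{Proof}. Let $B$ be a finite set generating the monoid $\Lambda^+$. For
$\beta\in B$ let $J_\beta$ be the set of $j\in\frac1d{\mathbb Z}$ with
$0<j\le n|\beta|$. Put
$$
f=\prod_{\beta\in B}\ \prod_{j\in J_\beta}\ \prod_{\nu\in W\beta}
\bigl(e^\nu-q^{2(\beta,\rho)+2j}\bigr)\in k[\Lambda]^W .
$$
All weights of $f$ have norm at most $\kappa n$, where
$\kappa=d\sum_\beta|\beta|^2\,\#(W\beta)$. Hence $f$ is a linear combination of
the characters $\ch V_\mu$ with $|\mu|\le\kappa n$.

Let $\lambda$ be dominant with $0<|\lambda|\le n$. Since $(\lambda,\lambda)>0$,
there is $\beta\in B$ with $(\lambda,\beta)>0$. The factor with $\nu=\beta$ and
$j=(\lambda,\beta)$ vanishes at $q^{2(\lambda+\rho)}$. On the other hand,
$(\nu,\rho)\le(\beta,\rho)$ for $\nu\in W\beta$, and $v$ is not a root of unity.
So no factor vanishes at $q^{2\rho}$. To obtain $\omega_n$, replace each
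$\ch V_\mu$ in $f/f(q^{2\rho})$ by $\epsilon_\mu V_\mu$. $\Box$

\st{Corollary 2.7}. Suppose that exactly two strands pass through $\Delta$, in
opposite directions, with colors $V_\lambda$ and $V_\mu$ of size at most $n$. If
$\lambda\ne\mu$, then $\Ad_\Delta(\omega_{2n})$ gives zero. If $\lambda=\mu$, it
gives a nonzero multiple of the graph in which both strands are cut at $\Delta$
and the two ends on each side are joined.

\st{Proof}. By Property 2.5 and Lemma 2.6, the operator is the projector of
$V_\lambda\otimes V_\mu^*$ onto its invariants. This is zero for
$\lambda\ne\mu$. For $\lambda=\mu$ it is the composite of evaluation and
coevaluation, divided by the quantum dimension. The latter is nonzero because
$\CC$ is semisimple. $\Box$

\st{Notation 2.8}. Fix disjoint discs $P_1,\ldots,P_b$ in a surface, called
{\it gates}. A set of colored points in the gates is a {\it gate object}. Using
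morphisms in the cylinders $P_s\times I$, we identify it with a tuple
$X=(X_1,\ldots,X_b)$ of objects of $\CC$. Disjoint union then corresponds to the
tensor product, and $\Hom(X,Y)$ will mean $\bigotimes_s\Hom_\CC(X_s,Y_s)$. We
call $X$ simple if every $X_s$ is simple, and put $\dim X=\prod_s\dim X_s$.

For a linear functor $E$ on gate objects put
$$
\|E\|=\sum_{Z\ {\rm simple}}\dim Z\cdot\dim_kE(Z).
$$
This is the dimension of $\bigoplus_Z Z^*\otimes E(Z)$, which for $E=\Sk(N;-)$
is the internal skein module of [GJS]. The multiplicities satisfy
$[Z\otimes T:Y]=[Y\otimes T^*:Z]$. Therefore, for every gate object $T$,
$$
\sum_{Z\ {\rm simple}}\dim Z\cdot\dim_kE(Z\otimes T)=\dim T\cdot\|E\|.\eqno(2.2)
$$

Consider $r$ oriented arcs with ends in the gates, colored by a tuple
$\bl=(\lambda_1,\ldots,\lambda_r)$. Put $|\bl|=\max|\lambda_i|$. The ends form a
gate object $T_\bl$, to which the $i$-th arc contributes $V_{\lambda_i}$ and
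$V_{\lambda_i}^*$. Thus
$$
\sum_{|\bl|\le n}\dim T_\bl=D(n)^r.\eqno(2.3)
$$

\st{Notation 2.9}. Let $\Sigma$ be a closed oriented surface with one gate in
each component, and let $g$ be the sum of the genera. Divide every gate into two
halves. Denote the union of the first halves by $P'$ and that of the second
halves by $P''$.

On each component take a cell decomposition with one vertex and one face,
together with its dual. This gives disjoint arcs $u_1,\ldots,u_{2g}$ that end in
$P''$ and avoid $P'$, and disjoint arcs $w_1,\ldots,w_{2g}$ that end in $P'$ and
avoid $P''$. The arc $u_i$ crosses $w_i$ once and misses $w_j$ for $j\ne i$.

For a gate object $Z$ in $P''$ put
$$
\Aa_n(Z)=\bigoplus_{|\bl|\le n}\Hom(T_\bl,Z),
$$
where $T_\bl$ is formed by the ends of the $u_i$. An element $x=(\varphi_\bl)$
and an object $X$ in $P'$ define a morphism $x_X:X\to X\sqcup Z$ of
$\SkCat(\Sigma)$, natural in $X$. It is the sum over $\bl$ of the following
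graphs. The strands of $X$ are vertical. The arcs $u_i$ lie at one level, are
colored by $\bl$, and enter the coupons $\varphi_\bl$ over $P''$. From these
coupons the strands of $Z$ rise to the top.

We also define ${\rm cup}_\bnu:X\to X\sqcup Y_\bnu$. It adds the arcs $w_i$,
colored by $\bnu$, with their ends turned upwards. The object $Y_\bnu$ lies in
$P'$.

\medskip
The elements $x$ for which all $x_X$ annihilate a given module form an ideal
that is stable under the adjoint action of the vertical discs over the $w_i$.
The next theorem shows that such an ideal is trivial, and it controls the colors
needed to see this.

\st{Theorem 2.10}. Let $x\in\Aa_n(Z)$ be nonzero and let $X$ be an object in
$P'$. There are morphisms $f_\bnu$ of $\SkCat(\Sigma)$ such that
$$
{\rm id}_X=\sum_{|\bnu|\le2\kappa n}
f_\bnu\circ x_{X\sqcup Y_\bnu}\circ{\rm cup}_\bnu.\eqno(2.4)
$$

\st{Proof}. Write $x=(\varphi_\bmu)$ and choose $\bl$ with $\varphi_\bl\ne0$. We
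build a skein in $\Sigma\times[0,5]$ in which the strands of $X$ are vertical.
\begin{itemize}
\item At level 1 put the arcs $w_i$, with their ends turned upwards.
\item At level 2 put $x$.
\item At level 3 put a second copy of the arcs $u_i$, colored by $\bl$ and
oppositely oriented, with their ends turned upwards.
\item At level 4 close the arcs of level 1 by second copies of the $w_i$.
\end{itemize}
Color each of the $2g$ resulting loops by $\omega_{2n}$. After these colors are
expanded, the skein has the form of the right side of (2.4), except that its
target is $X\sqcup Z\sqcup T_\bl^*$.

The $i$-th loop bounds the disc $w_i\times[1,4]$, and these discs are disjoint.
The $i$-th disc meets the rest of the graph only in $u_i\times\{2\}$ and
$u_i\times\{3\}$. By Corollary 2.7, every term with $\bmu\ne\bl$ vanishes. In
the remaining term the two copies of $u_i$ are cut and rejoined. The resulting
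caps retract along the disjoint bands $u_i\times[2,3]$ into $P''\times I$.

So the skein equals ${\rm id}_X\sqcup\psi$, where
$\psi\in\Hom(1,Z\otimes T_\bl^*)$ is a nonzero multiple of $\varphi_\bl$ with
its legs bent upwards. Bending legs is invertible, so $\psi\ne0$. By
semisimplicity $\psi$ has a left inverse. Composing with it gives (2.4). $\Box$

\section{Filtration of skein modules}

In this section we bound the growth of a skein module from above.

Let $M$ be a compact connected oriented 3-manifold with nonempty boundary. Let
$b$ be the number of components of $\partial M$ and $g$ the sum of their genera.
We present $M$ as a handlebody $H$ of genus $h$ with 2-handles attached along
disjoint curves $\gamma_1,\ldots,\gamma_r\subset\partial H$. In each component
of $\partial M$ choose one gate, lying in $\partial H$ away from the 2-handles.

Put $e=h+b-1$. Choose disjoint proper discs $\Delta_1,\ldots,\Delta_e$ in $H$
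that miss the gates and cut $H$ into $b$ balls, with one gate on each ball. We
have $\chi(M)=1-h+r$ and also $\chi(M)=\frac12\chi(\partial M)=b-g$. Hence
$$
e-r=g.\eqno(3.1)
$$

\st{Definition 3.1}. A ribbon graph in $H$, transverse to the discs, has
{\it weight} at most $n$ if for each $j$ the sizes of the colors at its crossings
with $\Delta_j$ add up to at most $n$. For a gate object $X$, let $F_n\Sk(H;X)$
be the span of these graphs. Let $F_n\Sk(M;X)$ be its image under the natural
map $\pi:\Sk(H;X)\to\Sk(M;X)$.

\medskip
Morphisms in the gates do not change the weight, so $F_n\Sk(H)$ and $F_n\Sk(M)$
are functors on gate objects. Every graph in $M$ can be moved off the cocores of
the 2-handles and then into $H$. Thus the filtration of $\Sk(M;X)$ is
exhaustive.

\st{Lemma 3.2}. $\|F_n\Sk(H)\|\le D(n)^e$.

\st{Proof}. Decompose the tensor product of the colors crossing $\Delta_j$ into
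simple objects. This reduces a graph of weight at most $n$ to a sum of graphs
crossing each $\Delta_j$ in one strand, of color $V_{\mu_j}$ with
$|\mu_j|\le n$. The part of such a graph in each of the $b$ balls evaluates to a
morphism of $\CC$. Hence $F_n\Sk(H;Z)$ is a quotient of
$\bigoplus_{|\bmu|\le n}\Hom(T_\bmu,Z)$, where $T_\bmu$ is formed by the colors
on the two sides of the $e$ discs. Multiply the dimensions by $\dim Z$, sum over
simple $Z$, and use (2.3). $\Box$

\st{Notation 3.3}. Every component of $\partial H\setminus\bigcup\gamma_i$
contains a gate. So there are disjoint arcs $a_1,\ldots,a_r$ in $\partial H$,
with ends in the gates, such that $a_i$ crosses $\gamma_i$ once and misses the
other curves $\gamma_j$. Let $\alpha_j$ and $\beta_j$ be the numbers of points
in which $\partial\Delta_j$ meets $\bigcup a_i$ and $\bigcup\gamma_i$,
respectively. Fix an integer $C\ge1$ such that
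$$
\alpha_j+2\kappa\beta_j\le C\qquad(1\le j\le e).
$$
The constant $C$ does not depend on $k$ or $q$.

\st{Theorem 3.4}. For all integers $m\ge0$ and $n\ge1$,
$$
\|F_m\Sk(M)\|\cdot D(n)^r\le D(m+Cn)^e.
$$

\st{Proof}. Insert a collar $\partial H\times[0,4]$ between $H$ and the
2-handles, and extend the discs $\Delta_j$ through it. Let $X$ be a gate object
disjoint from the arcs $a_i$. For $|\bl|\le n$, let $T_\bl$ be formed by the
ends of these arcs.

\st{Step 1}. We define two maps
$$
\Psi_\bl:\Sk(H;X\sqcup T_\bl)\to\Sk(H;X),\qquad
\Phi_\bl:\Sk(H;X)\to\Sk(M;X\sqcup T_\bl).
$$
In both, the strands of $X$ are continued vertically.

The map $\Psi_\bl$ uses the levels from 0 to $\frac52$. It continues the strands
of $T_\bl$ to level 2 and joins them in pairs along the arcs $a_i\times\{2\}$.
It also adds the loops $\gamma_i\times\{1\}$, with the surface framing and the
color $\omega_{2n}$. By the choice of $C$, it takes $F_m$ into $F_{m+Cn}$.

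The map $\Phi_\bl$ uses the remaining levels. It adds the arcs $a_i\times\{3\}$,
colored by $\bl$, with their ends turned upwards to $T_\bl$, and regards the
result as a skein in $M$.

\st{Step 2}. We compute $\Phi_\bl\Psi_\bmu$ for $|\bl|,|\bmu|\le n$. In $M$ the
loop $\gamma_i\times\{1\}$ bounds the disc formed by $\gamma_i\times[1,4]$ and
the core of the $i$-th 2-handle. These discs are disjoint, and they induce the
surface framing on the loops. The $i$-th disc meets the rest of the graph only
in $a_i\times\{2\}$ and $a_i\times\{3\}$. These two strands have colors
$V_{\mu_i}$ and $V_{\lambda_i}$ and opposite directions.

Apply Corollary 2.7. The composite is zero if $\bl\ne\bmu$. If $\bl=\bmu$, the
two copies of $a_i$ are cut and rejoined. Retracting the caps along the bands
$a_i\times[2,3]$ leaves vertical strands over the points of $T_\bl$. Therefore
$$
\Phi_\bl\Psi_\bmu=\delta_{\bl\bmu}\,c_\bl\,\pi,\qquad c_\bl\in k^*.\eqno(3.2)
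$$

\st{Step 3}. For each $\bl$ choose a subspace
$L_\bl\subset F_m\Sk(H;X\sqcup T_\bl)$ which $\pi$ maps isomorphically onto
$F_m\Sk(M;X\sqcup T_\bl)$. By (3.2), the sum of the maps $\Psi_\bl$ is injective
on $\bigoplus L_\bl$. Hence
$$
\sum_{|\bl|\le n}\dim_kF_m\Sk(M;X\otimes T_\bl)\le\dim_kF_{m+Cn}\Sk(H;X).
\eqno(3.3)
$$
Multiply (3.3) by $\dim X$ and sum over simple $X$. By (2.2) and (2.3), the left
side becomes $\|F_m\Sk(M)\|\,D(n)^r$. By Lemma 3.2, the right side is at most
$D(m+Cn)^e$. $\Box$

\section{On modules over the skein category}

Here we derive from Theorem 2.10 the matching lower bound. We keep the notation
of Section 3.

Let $\NN=\NN'/\NN''$ be a subquotient of the $\SkCat(\partial M)$-module
$\Sk(M;-)$. For a gate object $X$, let $F_m\NN(X)$ be the image of
$F_m\Sk(M;X)\cap\NN'(X)$ in $\NN(X)$. The numbers $\|F_m\NN\|$ are finite, and
they are additive along a chain of submodules.

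\st{Proposition 4.1}. There is a constant $c_1>0$ such that every nonzero
subquotient $\NN$ of $\Sk(M;-)$ satisfies
$$
\|F_m\NN\|\ge c_1\,m^{g\dim G}
$$
for all sufficiently large $m$.

\st{Proof}. Apply Notation 2.9 to $\Sigma=\partial M$. We may choose the arcs
$u_i$ and $w_i$ to avoid the discs in which the 2-handles meet $\partial M$.
They then lie in $\partial H$ and cross the curves $\partial\Delta_j$ a fixed
number of times. So there is an integer $C_1\ge1$, independent of $\NN$ and $n$,
with the following property. For $x\in\Aa_n(Z)$ and $|\bnu|\le2\kappa n$, each
of the morphisms $x_X$ and ${\rm cup}_\bnu$ raises the filtration by at most
$C_1n$.

Every object of $\SkCat(\Sigma)$ is isomorphic to an object in $P'$. Hence there
is a nonzero element $y\in F_{n_0}\NN(X_0)$ with $X_0$ in $P'$. Put $m=n_0+C_1n$
and $m'=n_0+2C_1n$. The action of the morphisms $x_X$ gives a linear map
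$$
\Aa_n(Z)\longrightarrow\bigoplus_{X\ {\rm simple}}
\Hom_k\bigl(F_m\NN(X),\,F_{m'}\NN(X\otimes Z)\bigr).\eqno(4.1)
$$

We claim that it is injective. Let $x$ lie in its kernel. By naturality and
semisimplicity, $x_X$ annihilates $F_m\NN(X)$ for every object $X$ in $P'$. In
particular it annihilates all the elements ${\rm cup}_\bnu(y)$ with
$|\bnu|\le2\kappa n$. If $x\ne0$, then (2.4) gives $y=0$, a contradiction.

Now compare dimensions in (4.1), multiply by $\dim Z$ and sum over simple $Z$.
By (2.3) the left side gives $D(n)^{2g}$. By (2.2) the right side gives
$$
\sum_X\dim_kF_m\NN(X)\cdot\dim X\cdot\|F_{m'}\NN\|
=\|F_m\NN\|\,\|F_{m'}\NN\|\le\|F_{m'}\NN\|^2 .
$$
Thus $\|F_{n_0+2C_1n}\NN\|\ge D(n)^g$ for all $n\ge1$. In view of (2.1), we can
take for $c_1$ any positive number less than
$\bigl(c/(2C_1)^{\dim G}\bigr)^g$. $\Box$

\section{Finiteness theorems and roots of unity}

For a closed connected oriented manifold $M$, denote by $M^\circ$ the complement
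of an open ball. A Heegaard splitting of genus $h$ presents $M^\circ$ as in
Section 3, with $b=1$, $g=0$ and $e=r=h$. Let $C$ be the constant of
Notation 3.3 for this presentation.

\st{Theorem 5.1}. Let $\CC$ satisfy Conditions 2.1 and 2.2, and let $M$ be a
closed connected oriented 3-manifold. Then
$$
\dim_k\Sk(M)\le C^{\,h\dim G}.
$$

\st{Proof}. By Theorem 3.4,
$$
\dim_kF_m\Sk(M^\circ;\emptyset)\le\|F_m\Sk(M^\circ)\|
\le\bigl(D(m+Cn)/D(n)\bigr)^h .
$$
Fix $m$ and let $n\to\infty$. By (2.1) the right side tends to $C^{h\dim G}$,
which does not depend on $m$. The filtration is exhaustive, and $\Sk(M^\circ)$
maps onto $\Sk(M)$. $\Box$

\st{Theorem 5.2}. Let $\CC$ satisfy Conditions 2.1 and 2.2. Let $M$ be a compact
connected oriented 3-manifold with nonempty boundary of total genus $g$. Then:\\
1) $\Sk(M;-)$ is holonomic: there are constants $c_1,c_2>0$ such that every
nonzero subquotient $\NN$ satisfies
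$c_1m^{g\dim G}\le\|F_m\NN\|\le c_2m^{g\dim G}$ for large $m$;\\
2) the $\SkCat(\partial M)$-module $\Sk(M;-)$ has length at most $c_2/c_1$;\\
3) the $\SkAlg(\partial M)$-module $\Sk(M)$ has length at most $c_2/c_1$, and in
particular it is finitely generated;\\
4) if $g>0$, then every element of $\Sk(M)$ has a nonzero annihilator in
$\SkAlg(\partial M)$. In particular the peripheral ideal, which is the
annihilator of the empty skein [FGL], is nonzero.

\st{Proof}.\\
1) The lower bound is Proposition 4.1. For the upper bound take $n=m$ in
Theorem 3.4 and use (2.1) and (3.1).

\noindent 2) Suppose that a chain of submodules has $s$ nonzero successive
quotients. By additivity and 1), we have $s\,c_1m^{g\dim G}\le c_2m^{g\dim G}$
for large $m$.

\noindent 3) Let $U$ be a submodule of $\Sk(M)$. Denote by $\widetilde U(X)$ the
span of the images of $U$ under all morphisms $\emptyset\to X$ of
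$\SkCat(\partial M)$. Then $\widetilde U$ is a submodule of $\Sk(M;-)$, and
$\widetilde U(\emptyset)=U$. So $U\mapsto\widetilde U$ preserves strict
inclusions, and 2) applies.

\noindent 4) Put $R=\SkAlg(\partial M)$. By 3), it is enough to show that $R$
has infinite length as a left module over itself.

Let $N$ be a disjoint union of handlebodies with boundary $\partial M$, and fix
a 1-handle in it. A circle running once through this handle, colored by
$V_\lambda$, gives an element $y_\lambda\in\Sk(N)$. We choose the circle so that
it becomes an unknot under an embedding of $N$ in $S^3$. Its value there is a
nonzero multiple of the quantum dimension, so $y_\lambda\ne0$.

The meridian of the handle, colored by $V_\mu$, is an element $z\in R$. It acts
on $y_\lambda$ by the scalar of Condition 2.2. The points $q^{2(\lambda+\rho)}$
lie in distinct $W$-orbits, and finitely many characters separate all
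$W$-orbits. So for some $\mu$ the element $z$ has infinitely many distinct
eigenvalues $t_1,t_2,\ldots$ on $\Sk(N)$. The left ideal
$R(z-t_1)\cdots(z-t_s)$ annihilates an eigenvector for $t_s$, while the preceding
ideal of this sequence does not. These ideals therefore decrease strictly.
$\Box$

\medskip
At a root of unity, the skein module of a closed manifold can be
infinite-dimensional [DKS]. However, the proof of (3.3) uses only colors of size
$O(m+n)$. It therefore remains valid below a level proportional to the order of
the root.

We make this precise for the Kauffman bracket. We now measure sizes by $|V_j|=j$
and take $\kappa=1$ in Notation 3.3. A link in $H$ has weight at most $n$ if it
meets each disc $\Delta_j$ in at most $n$ points.

\st{Theorem 5.3}. Let $A\in k^*$, and suppose that $A^4$ has finite order $l$.
Let $M$ be a closed oriented 3-manifold with a Heegaard splitting of genus
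$h\ge1$. If $n\ge1$ and $l>4h(C+1)n+2$, then the links of weight at most $n$
span a subspace of dimension at most $(C+1)^{3h}$ in the Kauffman bracket skein
module of $M$.

\st{Proof}. For $j\le l-2$ the Jones--Wenzl objects $V_j$ exist and have nonzero
quantum dimension. Tensor products of total size at most $l-2$ decompose by the
Clebsch--Gordan rule [T, Chapter XII]. A loop colored by $V_1$ acts on $V_j$ by
$t_j=-A^{2j+2}-A^{-2j-2}$, and
$$
t_j-t_0=-A^{-2j-2}(A^{2j}-1)(A^{2j+4}-1)\ne0\qquad(1\le j\le l-3).
$$
So $\omega_{2n}=\prod_{j=1}^{2n}(V_1-t_j)/(t_0-t_j)$ has size $2n$ and satisfies
Corollary 2.7.

Hence (3.3) holds for $M^\circ$, with $m=n$ and $X=V_s$, $s\le2hn$. The spanning
argument of Lemma 3.2 also holds at weight $(C+1)n$. The objects $X\otimes T_\bl$
and $T_\bmu$ occurring in them have size at most $4h(C+1)n$, so they decompose
as in characteristic zero.

Put $\delta=\dim_kF_n\Sk(M^\circ;\emptyset)$. The object $X\otimes T_\bl$
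contains the unit with multiplicity $[T_\bl^*:X]$. Therefore
$$
\delta\sum_{|\bl|\le n}[T_\bl^*:X]\ \le\sum_{|\bmu|\le(C+1)n}[T_\bmu:X].
$$
Multiply by $\dim X$ and sum over $s\le2hn$. All summands of $T_\bl^*$ lie in
this range, so $\delta\,D(n)^h\le D((C+1)n)^h$. Finally,
$D(n)=\frac16(n+1)(n+2)(2n+3)$, whence $D((C+1)n)\le(C+1)^3D(n)$. $\Box$

\begin{thebibliography}{DKS}
\bibitem[BK]{BK} B.~Bakalov, A.~Kirillov Jr., {\it Lectures on tensor categories
and modular functors}, Amer. Math. Soc., 2001.
\bibitem[BD]{BD} G.~Belletti, R.~Detcherry, An effective proof of finiteness for
Kauffman bracket skein modules, preprint, 2025.
\bibitem[B]{B} I.~N.~Bernstein, The analytic continuation of generalized
functions with respect to a parameter, Funct. Anal. Appl. 6 (1972).
\bibitem[C]{C} J.~Cooke, Excision of skein categories and factorisation
homology, Adv. Math. 414 (2023).
\bibitem[Co]{Co} S.~C.~Coutinho, {\it A primer of algebraic $D$-modules},
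Cambridge Univ. Press, 1995.
\bibitem[D]{D} R.~Detcherry, Infinite families of hyperbolic 3-manifolds with
finite-dimensional skein modules, J. London Math. Soc. 103 (2021).
\bibitem[DKS]{DKS} R.~Detcherry, E.~Kalfagianni, A.~Sikora, Kauffman bracket
skein modules of small 3-manifolds, Adv. Math. (2025).
\bibitem[FGL]{FGL} C.~Frohman, R.~Gelca, W.~Lofaro, The A-polynomial from the
noncommutative viewpoint, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[GJS]{GJS} S.~Gunningham, D.~Jordan, P.~Safronov, The finiteness
conjecture for skein modules, Invent. Math. 232 (2023).
\bibitem[Ja]{Ja} J.~C.~Jantzen, {\it Lectures on quantum groups},
Amer. Math. Soc., 1996.
\bibitem[JR]{JR} D.~Jordan, I.~Romaidis, Finiteness and holonomicity of skein
modules, preprint, 2025.
\bibitem[L]{L} W.~B.~R.~Lickorish, The skein method for three-manifold
invariants, J. Knot Theory Ramifications 2 (1993).
\bibitem[P]{P} A.~N.~Panov, Quantum solvable algebras. Ideals and
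representations at roots of 1, Transform. Groups 7 (2002).
\bibitem[T]{T} V.~G.~Turaev, {\it Quantum invariants of knots and 3-manifolds},
de Gruyter, 1994.
\end{thebibliography}
\end{document}
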